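\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{conj}[thm]{\sc Conjecture}
\newcommand{\proof}{\par\medskip\noindent{\sc Proof}: }
\newcommand{\remark}{\par\medskip\noindent\emph{Remark:} }
\newcommand{\blob}{\quad\rule{5pt}{5pt}\par\medskip}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dd}{\partial}

\begin{document}

\title{\bf On the Lieb--Solovej conjecture for\\
coherent states of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
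\maketitle

\begin{abstract}
The conjecture that coherent states maximize every convex functional of the
Husimi function is proved for all irreducible representations of compact
semisimple groups whose manifold of coherent states is K\"ahler--Einstein,
and for a cone of highest weights around each of these. This covers all
multiples of all fundamental weights, and a positive fraction of the
irreducible representations of each group. There are no other maximizers.
For the remaining representations we prove an averaged form of the
conjecture, which contains the known inequalities for powers and for the
Wehrl entropy.
\end{abstract}

\section{Introduction}

Wehrl \cite{W} attached to a density matrix $\rho$ the classical entropy of
its Husimi function $u_\rho(\Om)=\la\Om|\rho|\Om\ra$, where $\Om$ runs over
a family of coherent states. He expected this entropy to be smallest when
$\rho$ is itself coherent. Lieb \cite{L} confirmed this for Glauber states
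and raised the same question for spin. Schupp \cite{S} answered it for spin
$1$ and $3/2$, proved the companion inequality for integer powers of
$u_\rho$, and reported numerical evidence that many other convex functions
behave in the same way. In fact all of them do. Let $u_0$ be the Husimi
function of a coherent state and $d\Om$ the invariant probability measure.

\begin{thm}[\rm Lieb--Solovej \cite{LS1,LS2}]
In a symmetric representation of $SU(N)$, every density matrix $\rho$ and
every convex function $\Phi$ satisfy
\begin{equation}\label{main}
\int\Phi(u_\rho)\,d\Om\;\le\;\int\Phi(u_0)\,d\Om .
\end{equation}
\end{thm}

The cases of equality were found in \cite{F,KNOT} for $SU(2)$ and in
\cite{NRT} for $SU(N)$. Lieb and Solovej conjectured that (\ref{main})
extends to a wide class of groups and representations; for compact groups
the problem is restated in \cite{GO}.

For an arbitrary compact semisimple group, Sugita \cite{Su} proved
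(\ref{main}) for integer powers. Recently Zhang \cite{Z} proved it for
$x\ln x$, for $x^p$ with $p>1$ and for $-x^p$ with $0<p<1$, which settles
the entropy problem. General convex functions carry more information: their
inequalities amount to the sharp bound on the probability of finding a state
in a region of phase space of given volume. For simple groups we know of no
such result in the literature unless the coherent states form a projective
space. The proofs in \cite{LS1,LS2} pass through a majorization theorem for
quantum channels, and Reuvers \cite[Remark ``Cartan channels'']{R} has shown
that its natural extension fails for $SU(3)$ with highest weight $(8,4,0)$.

Our results depend on two numbers $0<c\le C$ that are read off from the
highest weight, see (\ref{cC}). They are the extreme eigenvalues of the
Ricci form of the manifold of coherent states. We prove (\ref{main}) for
\emph{all} convex $\Phi$ when $c=C$ (corollary~\ref{KE}) and, more
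generally, when $C/c$ is close to one (theorem~\ref{cone}). Among the cases
with $c=C$ are all rectangular Young diagrams, all spinor representations,
all fundamental representations of the exceptional groups, and the weight
$(8,4,0)$ just mentioned. For an \emph{arbitrary} highest weight we prove
(\ref{main}) for every function of the form
\begin{equation}\label{avg}
x\mapsto\Phi(x)+(C-c)\int_0^1\Phi(xy)\,y^{c-1}dy,\qquad\Phi\text{ convex}
\end{equation}
(theorem~\ref{general}). This class contains the functions treated in
\cite{Su,Z}.

We start as Zhang does, following a strategy of Frank and Lieb \cite{FL}:
vary a maximizer along the generators of the group and add up the second
variations with the help of the Casimir operator. For a power function the
first variation then disposes of all unknown terms. For general $\Phi$ one
term survives, an average of the logarithmic derivative of
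$\la\Om|\psi\ra$ over a level set of the Husimi function. The new step is
a sharp bound on this average. It comes from Berndtsson's complex version
of Pr\'ekopa's theorem \cite{B}, and this is how curvature enters.

We do not prove the conjecture in full. For highest weights outside our
cones, (\ref{main}) remains open for general convex $\Phi$.

\section{Coherent states of compact groups}

Let $G$ be a compact connected semisimple Lie group with Lie algebra $\g$,
and let $V$ be a non-trivial irreducible unitary representation. Elements
of $\g_\C$ are denoted by the same letters as the operators that represent
them, so that $\p=i\g$ consists of Hermitian operators. The Killing form
$X\cdot Y$ is positive on $\p$; let $T_a$ be an orthonormal basis of $\p$.

Fix a maximal torus and a set of positive roots, and regard roots and
weights as vectors in the Cartan subspace $\mathfrak a\subset\p$. Let
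$\lambda$ be the highest weight, $v$ a unit highest weight vector, and
$\delta$ half the sum of the positive roots. A vector $\xi\in\mathfrak a$ is
\emph{dominant} if $\xi\cdot\al\ge0$ for all positive roots $\al$; its
largest eigenvalue on $V$ is then $\lambda\cdot\xi$. Every vector of $\p$
can be rotated by $G$ into a dominant one. We choose root vectors with
$E_\al^*=E_{-\al}$ and $E_\al\cdot E_{-\al}=1$, so that
$[E_\al,E_{-\al}]=\al$.

The \emph{coherent states} are the vectors $\Om=kv$, $k\in G$, up to a phase.
They form a projective manifold $M\subset\mathbb P(V)$ of positive dimension.
Integrals without a stated domain are over $M$ with respect to $d\Om$, and
$|E|$ is the measure of $E\subset M$. For any vector $\psi$ we put
$u_\psi=|\la\Om|\psi\ra|^2$, and $u_0=u_v$. Since $M$ meets every hyperplane,
$u_\psi$ has a zero. For a density matrix $\rho$, Schur's lemma gives
$\int u_\rho=1/\dim V$; as $u_\rho$ is real analytic, $0<u_\rho<1$ almost
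everywhere.

We need two standard identities,
\begin{equation}\label{casimir}
\sum_aT_a^2=|\lambda|^2+2\delta\cdot\lambda,\qquad
\sum_aT_a\Om\otimes T_a\Om=|\lambda|^2\,\Om\otimes\Om .
\end{equation}
The first is the value of the Casimir operator. The second holds for $\Om=v$
because $E_\al v=0$ for $\al>0$, and then for all $\Om$ by invariance.

A unit vector $\psi$ has the mean value $\mu=\sum_a\la\psi|T_a\psi\ra T_a\in\p$,
and \cite{DF}
\begin{equation}\label{mu}
|\mu|\le|\lambda|,\quad\text{with equality exactly for coherent }\psi .
\end{equation}
Indeed, after a rotation $\mu$ is dominant and
$|\mu|^2=\la\psi|\mu\psi\ra\le\lambda\cdot\mu$. If $|\mu|=|\lambda|$, then
$\mu=\lambda$ and $\psi$ lies in the top eigenspace of $\lambda$, which is
$\C v$.

Let $\Sigma$ be the set of simple roots not orthogonal to $\lambda$, and let
$\kappa$ be the sum of all positive roots not orthogonal to $\lambda$.
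Then $2\delta-\kappa$ is the sum of the positive roots spanned by the simple
roots outside $\Sigma$. Hence $\kappa\cdot\al=0$ for simple
$\al\notin\Sigma$, and $\kappa\cdot\al\ge2\delta\cdot\al$ for $\al\in\Sigma$.
Define
\begin{equation}\label{cC}
c=\min_{\al\in\Sigma}\frac{\kappa\cdot\al}{\lambda\cdot\al},\qquad
C=\max_{\al\in\Sigma}\frac{\kappa\cdot\al}{\lambda\cdot\al},
\end{equation}
so that $\kappa-c\lambda$ and $C\lambda-\kappa$ are dominant.

These numbers have a geometric meaning. In local holomorphic coordinates $x$
on $M$, write $d\Om=e^{-\phi}|dx|^2$ and let $\tilde\Om(x)\in V$ be a
holomorphic lift. The Fubini--Study form
$\omega=i\dd\bar\dd\ln\|\tilde\Om\|^2$ and the Ricci form
$\mathrm{Ric}=i\dd\bar\dd\phi$ are the invariant $(1,1)$-forms belonging to
the weights $\lambda$ and $\kappa$. Such forms depend linearly on the weight
and are non-negative for dominant weights \cite{BH}, \cite[chapter 8]{Be}.
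Therefore
\begin{equation}\label{ricci}
c\,\omega\le\mathrm{Ric}\le C\omega ,
\end{equation}
and $c=C$ says that $(M,\omega)$ is K\"ahler--Einstein. For spin $j$ one has
$c=C=1/j$.

The right side of (\ref{main}) is explicit. By Schur orthogonality and Weyl's
dimension formula,
$\int u_0^p=\prod_{\al>0}(1+p\,\lambda\cdot\al/\delta\cdot\al)^{-1}$ for
$p=1,2,\dots$. A bounded random variable is determined by its moments, so
\begin{equation}\label{law}
u_0\ \text{ has the distribution of }\
\prod_{\al>0}U_\al^{\,\lambda\cdot\al/\delta\cdot\al},
\end{equation}
with independent $U_\al$ uniform in $(0,1)$.

We state the conjecture together with its cases of equality. The integrals
may be $+\infty$.

\begin{conj}[\rm Lieb--Solovej]\label{conj}
Inequality (\ref{main}) holds for every convex $\Phi:(0,1)\to\R$ and every
density matrix $\rho$ on $V$. If $\Phi$ is not affine and the right side is
finite, equality holds only for $\rho=|\Om\ra\la\Om|$.
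\end{conj}

\remark If (\ref{main}) holds for all convex functions on $V_1$ and on
$V_2$, it also holds on the representation $V_1\otimes V_2$ of
$G_1\times G_2$. For fixed $\Om_1$, the operator $\la\Om_1|\rho|\Om_1\ra$ is
$u_{\rho_1}(\Om_1)$ times a density matrix on $V_2$, where $\rho_1$ is the
reduced density matrix. One applies (\ref{main}) in the second variable and
then in the first.

\section{Proof of the conjecture in the K\"ahler--Einstein case}

We shall first derive some identities for the logarithmic derivative of
$\la\Om|\psi\ra$, then bound its averages, and finally insert this bound
into a maximum principle. The equality $c=C$ is not assumed until
corollary~\ref{KE}.

For $\psi\ne0$ and $X\in\g_\C$ put
\[
\ph=\ln u_\psi,\qquad Z_X=\frac{\la\Om|X\psi\ra}{\la\Om|\psi\ra},\qquad
Z=\sum_aZ_{T_a}T_a .
\]
A \emph{profile} is a smooth real function on $\R$ that vanishes near
$-\infty$. Under an integral sign, a function of one real variable written
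without an argument is evaluated at $\ph$; thus $\int\chi Z$ means
$\int\chi(\ph)Z\,d\Om$. If $\chi$ is a profile, this integrand vanishes
near the zeros of $u_\psi$ and is smooth. For $\xi\in\p$ let
\begin{equation}\label{Q}
Q_\xi(\chi)=(|\lambda|^2+|\xi|^2)\int\chi\;-\;2\,\xi\cdot\int\chi Z .
\end{equation}

\begin{lemma}\label{ident}
For every profile $\chi$ the vector $\int\chi Z$ lies in $\p$. For
$\xi\in\p$ and $X\in\g_\C$,
\begin{align}
&\sum_a\int\chi'\,|Z_{T_a}-\xi\cdot T_a|^2
 =Q_\xi(\chi')+2\delta\cdot\lambda\int\chi ,\label{trace}\\
&\int\chi'\,\bigl(|Z_{X^*}|^2-|Z_X|^2\bigr)=\int\chi\,Z_{[X,X^*]} .\label{comm}
\end{align}
\end{lemma}

\remark Identity (\ref{trace}) is a form of the Casimir computation in
\cite[section 3]{Z}.

\proof Let $A\in\p$. Integrals do not change under $\Om\to e^{-isA}\Om$,
and the derivative of $\ph$ with respect to $s$ at $s=0$ is
$i(Z_A-\bar Z_A)$. Applied to a primitive of $\chi$, this shows that
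$\int\chi Z_A$ is real. Applied to $\chi(\ph)Z_Y$ with $Y\in\g_\C$, it gives
\[
\int\chi'\,\overline{Z_{A^*}}\,Z_Y=\int\chi'\,Z_AZ_Y+
\int\chi\,\Bigl(\frac{\la\Om|AY\psi\ra}{\la\Om|\psi\ra}-Z_AZ_Y\Bigr).
\]
Both sides are complex linear in $A$, so this holds for all $A\in\g_\C$.
Subtracting the case $(A,Y)=(X^*,X)$ from the case $(X,X^*)$ gives
(\ref{comm}). By (\ref{casimir}), $\sum_aZ_{T_a}^2=|\lambda|^2$, and summing
the cases $A=Y=T_a$ gives
$\sum_a\int\chi'|Z_{T_a}|^2=|\lambda|^2\int\chi'+2\delta\cdot\lambda\int\chi$.
Expanding the square yields (\ref{trace}).\blob

The bound we are after is
\begin{equation}\label{N}
\Bigl|\int\chi Z\Bigr|\le|\lambda|\int\chi .
\end{equation}
It is equivalent to $Q_\xi(\chi)\ge0$ for all $\xi\in\p$ with
$|\xi|=|\lambda|$, and it is preserved under positive combinations of
profiles. There is no pointwise reason for it, since $Z$ has poles. We use
the following result, stated here for smooth data.

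\begin{thm}[\rm Berndtsson {\cite[theorem 1.1]{B}}]\label{bern}
Let $M$ be a compact complex manifold with ample anticanonical bundle, and
let $\nu_\zeta$, $\zeta\in\C$, be volume forms on $M$. Suppose that in local
holomorphic coordinates $\nu_\zeta=e^{-\Theta(\zeta,x)}|dx|^2$, where
$\Theta$ is smooth and plurisubharmonic in $(\zeta,x)$. Then
$-\ln\nu_\zeta(M)$ is subharmonic in $\zeta$.
\end{thm}

Let $\theta$ be a convex profile with $0\le\theta'\le c$, and put
\begin{equation}\label{gamma}
\ga=\theta'e^{-\theta},\qquad I=\int e^{-\theta},\qquad
\sigma=\frac1I\int\ga\;\le\;c .
\end{equation}

\begin{lemma}\label{key}
Suppose that $\int\ga>0$, and rotate $\psi$ so that $z=\int\ga Z\big/\!\int\ga$
is dominant. Then
\begin{equation}\label{poly}
\eta\cdot(\lambda-z)\ge0\quad\text{for every dominant }\eta .
\end{equation}
Moreover, for all $\xi\in\p$ and $b\in\R$,
\begin{equation}\label{keyineq}
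Q_\xi(\ga'+b\ga)\ge\Bigl[\,b\,(|\lambda|^2-|z|^2)-C\lambda\cdot(\lambda-z)
+(b-\sigma)|z-\xi|^2\Bigr]\int\ga .
\end{equation}
In particular, $\chi=\ga'+C\ga$ satisfies (\ref{N}).
\end{lemma}

\remark Replacing $\psi$ by $k\psi$, $k\in G$, rotates $\int\chi Z$ and does
not change $\int\chi$, so it does not affect (\ref{N}). If $\int\ga=0$, then
$\ga(\ph)$ vanishes identically; so does $\ga'(\ph)$, because $\ga\ge0$. In
that case (\ref{N}) is trivial for $\ga'+b\ga$. The passage from convexity
and boundedness to monotonicity in the proof below is familiar from
\cite{BL}.

\proof For $X\in\g_\C$ and $w\in\C$ let $\psi_\zeta=e^{\zeta(X-w)}\psi$,
$\ph_\zeta=\ln u_{\psi_\zeta}$ and
\[
W(\zeta)=-\ln\int e^{-\theta(\ph_\zeta)} .
\]
Locally
$\ph_\zeta=\ln|\la\psi_\zeta|\tilde\Om(x)\ra|^2-\ln\|\tilde\Om(x)\|^2$, and
the first term is pluriharmonic in $(\bar\zeta,x)$ where it is finite. The
function $\Theta=\phi+\theta(\ph_\zeta)$ is smooth, and in these variables
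\[
i\dd\bar\dd\Theta=\mathrm{Ric}-\theta'\omega
+\theta''\,i\dd\ph_\zeta\wedge\bar\dd\ph_\zeta\ge0
\]
by (\ref{ricci}). Theorem~\ref{bern} shows that $W$ is subharmonic in
$\bar\zeta$, and hence in $\zeta$.

Take first $X=\eta$ dominant and $w=\lambda\cdot\eta$. Then $W$ depends only
on $\operatorname{Re}\zeta$, so it is convex on the real axis. For
$\zeta\ge0$ we have $\|\psi_\zeta\|\le\|\psi\|$ and thus
$W(\zeta)\le\theta(\ln\|\psi\|^2)$. A convex function that is bounded above
on $[0,\infty)$ has $W'(0)\le0$. Since
$W'(0)=2\sigma\,\eta\cdot(z-\lambda)$, this is (\ref{poly}).

Next take any $X$ and $w=\xi\cdot X$. At $\zeta=0$ we have
$\dd_\zeta\ph_\zeta=Z_X-\xi\cdot X$, so $\dd_\zeta\dd_{\bar\zeta}W(0)\ge0$
reads
\[
H(X):=\int\ga'\,|Z_X-\xi\cdot X|^2
+\frac1I\Bigl|\int\ga\,(Z_X-\xi\cdot X)\Bigr|^2\ge0 .
\]
We evaluate the trace of the Hermitian form $H$ in two orthonormal bases of
$\g_\C$. In the basis $T_a$, identity (\ref{trace}) gives
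\[
\operatorname{tr}H=Q_\xi(\ga')
+\bigl(2\delta\cdot\lambda+\sigma|z-\xi|^2\bigr)\int\ga .
\]
The other basis consists of the $E_{\pm\al}$ and an orthonormal basis of
$\mathfrak a$. The vectors $\xi$, $\int\ga Z$ and $\int\ga'Z$ all lie in
$\p$, so their $E_\al$ and $E_{-\al}$ components are complex conjugates.
Consequently everything cancels in $H(E_{-\al})-H(E_\al)$ except the left
side of (\ref{comm}), and
\[
H(E_{-\al})-H(E_\al)=\al\cdot z\int\ga .
\]
As $H\ge0$, summing over $\al>0$ gives
$\operatorname{tr}H\ge2\delta\cdot z\int\ga$. Therefore
\begin{equation}\label{step}
Q_\xi(\ga')\ge-\bigl[\,2\delta\cdot(\lambda-z)+\sigma|z-\xi|^2\bigr]\int\ga .
\end{equation}
Now $(2\delta-\kappa)\cdot\lambda=0$, while $(2\delta-\kappa)\cdot z\ge0$
because $z$ is dominant. With (\ref{poly}) for $\eta=C\lambda-\kappa$ we get
\[
2\delta\cdot(\lambda-z)\le\kappa\cdot(\lambda-z)\le C\lambda\cdot(\lambda-z).
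\]
Insert this into (\ref{step}) and add $b$ times
$Q_\xi(\ga)=(|\lambda|^2-|z|^2+|z-\xi|^2)\int\ga$. The result is
(\ref{keyineq}). For $b=C$ the bracket there equals
$Cz\cdot(\lambda-z)+(C-\sigma)|z-\xi|^2$, which is non-negative by
(\ref{poly}) and (\ref{gamma}).\blob

To turn these profiles into arbitrary ones we let $\theta$ develop a corner.
Choose convex profiles $\theta_k$ with $\theta_k=0$ on $(-\infty,0]$ and
$\theta_k'=c$ on $[1/k,\infty)$, and let $\ga_k=\theta_k'e^{-\theta_k}$.

\begin{lemma}\label{limit}
Let $h\ge0$ be smooth with compact support, and let $K\ge0$ and $b=c+K$.
Suppose that for all large $k$ and all $s$ in the support of $h$, the profile
$\ga_k'+b\ga_k$ satisfies (\ref{N}) at the vector $e^{-s/2}\psi$. Then
(\ref{N}) holds at $\psi$ for
\begin{equation}\label{chi}
\chi(x)=h(x)+K\int_0^\infty h(x-y)\,e^{-cy}dy .
\end{equation}
\end{lemma}

\proof The factor $e^{-s/2}$ replaces $\ph$ by $\ph-s$ and leaves $Z$
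unchanged. Integrating against $h(s)\,ds$, we see that (\ref{N}) holds at
$\psi$ for $h*(\ga_k'+b\ga_k)=(h'+bh)*\ga_k$. The $\ga_k$ converge boundedly
to $c\,e^{-cy}\,1_{y>0}$. Hence these convolutions converge locally
uniformly, and an integration by parts identifies their limit as $c\chi$.
They all vanish to the left of the support of $h$, and $Z$ is bounded where
$\ph$ is bounded below, so (\ref{N}) passes to the limit.\blob

We come to the maximum principle. Write
\[
J_b\Phi(x)=\int_0^1\Phi(xy)\,y^{b-1}dy\qquad(b>0).
\]
This operation preserves convexity and maps affine functions to affine
functions. If $\Phi\ge0$ is convex on $[0,1]$ and $\Phi(0)=0$, then
\begin{equation}\label{Jbound}
0\le J_b\Phi\le\Phi/(1+b).
\end{equation}
Fix $K\ge0$. Given $0<t<1$, choose smooth convex functions $\Phi_n$ on
$[0,\infty)$ with $\Phi_n=0$ on $[0,t]$ and $\Phi_n'=1$ on $[t+1/n,\infty)$.
They differ from $(x-t)_+$ by at most $1/n$. Put
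\[
F_n=\Phi_n+KJ_c\Phi_n,\qquad S_n(\psi)=\int F_n(u_\psi),\qquad
\chi_n(\ln x)=x^2F_n''(x).
\]
Then $\chi_n$ has the form (\ref{chi}), with $h=h_n$ defined by
$h_n(\ln x)=x^2\Phi_n''(x)$.

\begin{lemma}\label{max}
Suppose that for each $0<t<1$ there is an $\ep_0>0$ with the following
property: for all large $n$, the profile $\chi_n$ satisfies (\ref{N}) at
every unit vector $\psi$ with $S_n(\psi)\ge S_n(v)-\ep_0$. Then for every
convex $\Phi:(0,1)\to\R$ and every density matrix $\rho$, the function
$F=\Phi+KJ_c\Phi$ satisfies
\begin{equation}\label{Fineq}
\int F(u_\rho)\le\int F(u_0).
\end{equation}
If $\Phi$ is not affine and the right side is finite, equality holds only
for coherent $\rho$. (For $K=0$ it is understood that $F=\Phi$.)
\end{lemma}

\proof Fix $t$. For a smooth function $f$ on the unit sphere of $V$ define
\[
Lf(\psi)=\sum_a\Bigl(\frac{d^2}{d\tau^2}+2\mu_a\frac{d}{d\tau}\Bigr)
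f\Bigl(\frac{e^{\tau T_a/2}\psi}{\|e^{\tau T_a/2}\psi\|}\Bigr)\Big|_{\tau=0},
\qquad\mu_a=\la\psi|T_a\psi\ra .
\]
At a maximum of $f$ we have $Lf\le0$.

Let us compute $LS_n$. Put $\Psi(x)=F_n(e^x)$, so that
$\Psi''-\Psi'=\chi_n$. The integral of $\Psi(\ph)$ for the vector
$e^{\zeta(T_a-\mu_a)/2}\psi$ depends only on $\tau=\operatorname{Re}\zeta$.
Its second $\tau$-derivative is therefore its Laplacian in $\zeta$, and at
$\zeta=0$ its first two $\tau$-derivatives are $\int\Psi'(Z_{T_a}-\mu_a)$ and
$\int\Psi''|Z_{T_a}-\mu_a|^2$. Normalizing the vector lowers $\ph$ by
$\frac12\tau^2(\la\psi|T_a^2\psi\ra-\mu_a^2)+O(\tau^3)$. With
(\ref{casimir}) and (\ref{trace}) we obtain
\begin{align}
LS_n&=Q_\mu(\Psi'')-(|\lambda|^2-|\mu|^2)\int\Psi'
+2\mu\cdot\int\Psi'\,(Z-\mu)\nonumber\\
&=Q_\mu(\Psi'')-Q_\mu(\Psi')=Q_\mu(\chi_n).\label{LS}
\end{align}
Wherever (\ref{N}) holds for $\chi_n$, this is at least
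$(|\lambda|-|\mu|)^2\int\chi_n$.

Next we bound $\int\chi_n$ from below. The functions $u_\psi$, $\|\psi\|=1$,
are uniformly Lipschitz and each has a zero, so $|\{u_\psi\le t\}|$ is
bounded below uniformly in $\psi$. The function $f=\Phi_n'(u_\psi)\ge0$
vanishes on this set. The $L^1$ Poincar\'e inequality on $M$ therefore gives
$\int f\le A_1\int|\nabla f|\le A_2\int\Phi_n''(u_\psi)$, with constants
independent of $n$ and $\psi$. Moreover
$\chi_n(\ph)\ge t^2\Phi_n''(u_\psi)$, while $f\ge\Phi_n(u_\psi)$ and
$F_n\le(1+K)\Phi_n$. Thus $\int\chi_n\ge A\,S_n(\psi)$ with $A>0$ independent
of $n$ and $\psi$. For large $n$ we conclude that
\begin{equation}\label{sub}
LS_n\ge A\,(|\lambda|-|\mu|)^2S_n\qquad\text{wherever }S_n\ge S_n(v)-\ep_0 .
\end{equation}

The $S_n$ converge uniformly to $S(\psi)=\int F(u_\psi)$, where $F$ is formed
from $\Phi(x)=(x-t)_+$; note that $S(v)>0$. Let $\psi_0$ be a unit vector
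that is not coherent. Choose a smooth function $0\le B\le1$ on the unit
sphere with $B(\psi_0)=1$ whose support contains no coherent state. By
(\ref{mu}), $(|\lambda|-|\mu|)^2\ge m>0$ on this support. Take $\ep>0$ so
small that
\[
\ep\le\ep_0,\qquad\ep\le S(v)/3,\qquad\ep\max|LB|<\tfrac12AmS(v).
\]
Let $n$ be large and let $\psi$ maximize $S_n+\ep B$. Then
$S_n(\psi)\ge S_n(v)-\ep\ge S(v)/2$, and by (\ref{sub})
\[
0\ge LS_n(\psi)+\ep LB(\psi)\ge\tfrac12AS(v)(|\lambda|-|\mu|)^2+\ep LB(\psi).
\]
This is impossible on the support of $B$. Off the support $LB=0$, and so
$|\mu|=|\lambda|$. Thus $\psi$ is coherent and
$S_n(\psi_0)+\ep\le S_n(v)$. In the limit, $S(\psi_0)<S(v)$.

For a density matrix with spectral decomposition
$\rho=\sum p_i|\psi_i\ra\la\psi_i|$, $p_i>0$, convexity gives
$\int F(u_\rho)\le\sum p_iS(\psi_i)\le S(v)$. Equality forces all $\psi_i$
to be coherent. If there are at least two of them, then
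$u_{\psi_1}>t>u_{\psi_2}$ near $\Om=\psi_1$, and the first inequality is
strict. This proves the lemma for $\Phi(x)=(x-t)_+$.

Affine functions contribute the same amount for every $\rho$, so the lemma
also holds for $(t-x)_+$. A general convex $\Phi$ is an affine function plus
\[
\int_{(0,1/2]}(t-x)_+\,\Phi''(dt)+\int_{(1/2,1)}(x-t)_+\,\Phi''(dt),
\]
where the measure $\Phi''\ge0$ vanishes only if $\Phi$ is affine. Tonelli's
theorem completes the proof.\blob

\begin{thm}\label{general}
Let $V$ be any non-trivial irreducible representation, let $\Phi$ be convex
on $(0,1)$, and let $F=\Phi+(C-c)J_c\Phi$ be the function (\ref{avg}). Then
(\ref{Fineq}) holds for every density matrix $\rho$. If $\Phi$ is not affine
and the right side is finite, equality holds if and only if $\rho$ is a
coherent state.
\end{thm}

\proof Take $K=C-c$. By lemmas \ref{key} and \ref{limit}, $\chi_n$ satisfies
(\ref{N}) at every $\psi$. Now apply lemma~\ref{max}.\blob

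\begin{cor}[\rm K\"ahler--Einstein weights]\label{KE}
Conjecture~\ref{conj} holds if $c=C$, that is, if $\lambda$ is proportional
to $\kappa$.
\end{cor}

\remark The condition is automatic when $\Sigma$ has one element, that is,
for every multiple of a fundamental weight of any group. Examples are Slater
determinants, all other rectangular Young diagrams of $SU(N)$, and the
fermionic Gaussian states in the spinor representations. The condition also
holds for multiples of $\delta$ and for multiples of the highest root of a
simple group.

The inequality for all convex functions gives the sharp concentration bound
mentioned in the introduction. For Glauber and Bloch states, bounds of this
type are in \cite{NT,F,KNOT}.

\begin{cor}[\rm concentration]\label{FK}
Assume that conjecture~\ref{conj} holds for $V$. Let $0<|E|<1$, and choose
$t$ with $|\{u_0>t\}|=|E|$. Then
\[
\int_Eu_\rho\le\int_{\{u_0>t\}}u_0 ,
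\]
with equality if and only if $\rho$ is coherent and $E=\{u_\rho>t\}$ up to a
null set.
\end{cor}

\proof We have
$\int_Eu_\rho\le t|E|+\int(u_\rho-t)_+\le t|E|+\int(u_0-t)_+$, and the last
expression is the asserted bound. Equality in the second step requires
$\rho$ to be coherent. Equality in the first step then determines $E$,
because $|\{u_\rho=t\}|=0$ by (\ref{law}).\blob

\section{Other highest weights}

Theorem~\ref{general} has consequences for every representation.

\begin{cor}[\rm all weights]\label{all}
Let $V$ be any non-trivial irreducible representation.
\begin{enumerate}
\item[(a)] The assertions of conjecture~\ref{conj} hold for $x\ln x$, for
$-\ln x$, and for $x^p/(p(p-1))$ with $p>-c$, $p\ne0,1$.
\item[(b)] They hold for every convex $F\in C[0,1]$ for which $F''$ is a
function and $x^{2+c}F''(x)$ is non-decreasing.
\item[(c)] If $\Phi\ge0$ is convex on $[0,1]$ and $\Phi(0)=0$, then
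\[
\int\Phi(u_\rho)\le\frac{1+C}{1+c}\int\Phi(u_0).
\]
\end{enumerate}
\end{cor}

\remark The cases $x\ln x$ and $p>0$ of (a) are Zhang's theorem \cite{Z}.
Part (b) covers, for instance, $(x-t)_+^2$. Along a ray $N\lambda$ the
numbers $c$ and $C$ are proportional to $1/N$, so the factor in (c) is
$1+O(1/N)$.

\proof For the functions in (a), (\ref{avg}) is a positive multiple of $\Phi$
plus an affine function. For (b) put $\Phi=F-(C-c)J_CF$. The identity
$J_c-J_C=(C-c)J_cJ_C$ shows that $F=\Phi+(C-c)J_c\Phi$. If $C>c$, the
hypothesis $F''(xy)\le y^{-2-c}F''(x)$ for $0<y<1$ gives
\[
\Phi''(x)=F''(x)-(C-c)\int_0^1F''(xy)\,y^{C+1}dy\ge0 ,
\]
so theorem~\ref{general} applies. Part (c) follows from
theorem~\ref{general} and (\ref{Jbound}).\blob

Lemma~\ref{max} asks for (\ref{N}) only at states that do nearly as well as
a coherent state. For these, part (b) lets us show that $\sigma$ stays away
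from $c$. The last term in (\ref{keyineq}), which we have so far discarded,
can then compensate for a small difference between $C$ and $c$.

\begin{thm}\label{cone}
Conjecture~\ref{conj} holds whenever
\begin{equation}\label{conecond}
\frac Cc-1\le\frac{\beta^2}{512},\qquad
\beta=\min_{\al\in\Sigma}\frac{\lambda\cdot\al}{|\lambda|\,|\al|} .
\end{equation}
\end{thm}

\remark Condition (\ref{conecond}) is invariant under scaling of $\lambda$.
In each face of the Weyl chamber it holds on a relatively open cone around
the K\"ahler--Einstein ray. In particular it holds on an open cone around
$\delta$, and hence for a positive fraction of the dominant weights in a
large ball. We have not tried to optimize the constant.

\proof We first show that in the setting of lemma~\ref{key}
\begin{equation}\label{claim}
\sigma\le\tfrac{31}{32}\,c\quad\Longrightarrow\quad
\ga'+c\ga\ \text{ satisfies (\ref{N})}.
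\end{equation}
Put $a=z\cdot(\lambda-z)$ and $d=|\lambda-z|$. By (\ref{poly}), $a\ge0$. We
have $\lambda\cdot(\lambda-z)=a+d^2$ and $|\lambda|^2-|z|^2=2a+d^2$. For
$b=c$ and $|\xi|=|\lambda|$, the bracket in (\ref{keyineq}) is therefore at
least $c$ times
\begin{equation}\label{bracket}
a+\frac1{32}(|\lambda|-|z|)^2-\frac{\beta^2}{512}(a+d^2).
\end{equation}
If $z-\lambda/2$ is dominant, (\ref{poly}) gives $a\ge(a+d^2)/2$, and
(\ref{bracket}) is non-negative. Otherwise
$z\cdot\al<\lambda\cdot\al/2$ for some simple root $\al$. This root belongs
to $\Sigma$ because $z$ is dominant, and so $d\ge\beta|\lambda|/2$. Then
\[
(|\lambda|-|z|)^2\ge\frac{(a+d^2)^2}{4|\lambda|^2}\ge\frac{\beta^2}{16}(a+d^2),
\]
and (\ref{bracket}) is again non-negative. This proves (\ref{claim}).

Let $1/r=\max_{\al\in\Sigma}\lambda\cdot\al/\delta\cdot\al$, the largest
Dynkin label of $\lambda$. Then $r\le1$, and $c\ge2r$ because
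$\kappa\cdot\al\ge2\delta\cdot\al$ on $\Sigma$. By (\ref{law}), $u_0$ is
distributed like $U^{1/r}R$, with $U$ uniform and $R>0$ independent of $U$.
Hence $P(x)=|\{u_0\le x\}|$ is the expectation of $\min\{1,(x/R)^r\}$, and
\begin{equation}\label{P}
P(x)/x^r\ \text{ is positive and non-increasing for }x>0 .
\end{equation}

We verify the hypothesis of lemma~\ref{max} with $K=0$. Fix $t$ and put
$\ep_0=tP(t)/12$ and $t'=4t/3$. Let $n$ be so large that $2/n\le\ep_0$, and
$k$ so large that $(t+1/n)e^{1/k}\le t'$. Let $\psi$ be a unit vector with
$S_n(\psi)\ge S_n(v)-\ep_0$. Since $\int u_\psi=\int u_0$, we have
\[
t\,|\{u_\psi\le t\}|\ge\int(t-u_\psi)_+\ge\int(t-u_0)_+-2\ep_0 .
\]
By (\ref{P}), $\int(t-u_0)_+=\int_0^tP(x)\,dx\ge tP(t)/2$. Thus
\begin{equation}\label{lower}
|\{u_\psi\le t\}|\ge P(t)/3 .
\end{equation}

Now let $s$ be in the support of $h_n$, so that $t\le e^s\le t+1/n$.
Consider the quantities (\ref{gamma}) for $\theta_k$ and the vector
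$e^{-s/2}\psi$. From $\theta_k(x)\ge c\,(x-1/k)_+$ and $c\ge2r$ we get
\[
I\le\int\min\{1,(u_\psi/t')^{-2r}\}\le4\int(1+u_\psi/t')^{-2r}
\le4\int(1+u_0/t')^{-2r}.
\]
The last step is corollary~\ref{all}(b), which applies because $c\ge2r$.
Using (\ref{P}) again,
\begin{equation}\label{upper}
I\le4\int\min\{1,(u_0/t')^{-2r}\}=8r\int_1^\infty P(yt')\,y^{-2r-1}dy
\le8P(t')\le\tfrac{32}3P(t).
\end{equation}
On the set $\{u_\psi\le t\}$ both $\theta_k(\ph-s)$ and $\theta_k'(\ph-s)$
vanish. Hence (\ref{lower}) and (\ref{upper}) give
\[
1-\frac\sigma c\ge\frac{|\{u_\psi\le t\}|}{I}\ge\frac1{32}.
\]
By (\ref{claim}) and lemma~\ref{limit}, $\chi_n=h_n$ satisfies (\ref{N}) at
$\psi$. Lemma~\ref{max} now gives the theorem.\blob

A small case that is not covered is the $15$-dimensional representation of
$SU(3)$ with Dynkin labels $(2,1)$, for which $c=1$ and $C=2$. By
lemma~\ref{max}, the conjecture would follow for this and every other
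representation if (\ref{N}) were known for all non-negative profiles. Lemmas
\ref{key} and \ref{limit} show that this is so in the K\"ahler--Einstein
case. We do not know whether it is true in general.

\end{document}
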